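\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
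\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Lipschitz needle decompositions and the structure of curvature-dimension spaces of Finsler type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The needle decompositions constructed by Cavalletti--Mondino on curvature-dimension spaces, and by Ohta on Finsler manifolds, are only measurable. We prove that they are Lipschitz, with a uniform constant, on every $\CD(K,N)$-space whose cotangent norms are uniformly convex and smooth. This class contains the $\RCD(K,N)$-spaces. It also contains all limits, collapsed or not, of reversible Finsler manifolds with $\Ric_N \ge K$ and bounded convexity and smoothness constants. We deduce a structure theory of Cheeger--Colding type. Such a space is non-branching and rectifiable, has constant dimension, and has a unique normed tangent cone almost everywhere. When $K=0$, a line splits off in the bi-Lipschitz sense. Neither heat flow nor Bochner's inequality is used.
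\medskip

\noindent
{\it Mathematics Subject Classification (2020)}: 53C23, 53C60, 49Q22
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Klartag \cite{Kl} showed that a $1$-Lipschitz function cuts a weighted Riemannian manifold into geodesics, the \emph{needles}, which inherit its lower Ricci curvature bound. Cavalletti and Mondino \cite{CM} extended this to essentially non-branching spaces satisfying the curvature-dimension condition $\CD(K,N)$ of Sturm and Lott--Villani \cite{St,LV}, and Ohta \cite{Oneedle} extended it to Finsler manifolds. One feature is lost in both extensions. Klartag's needles fit together in a Lipschitz manner, by a $C^{1,1}$-calculus on the manifold, whereas those of \cite{CM,Oneedle} form only a measurable family. Ohta points out that this calculus seems hard to reproduce on non-smooth spaces, and leaves open whether Klartag's construction works on Finsler manifolds. Measurability suffices for integral inequalities, but it gives little control on the shape of the space. Rigidity is accordingly one of the problems left open in \cite[\S 8(E)]{Oneedle}.

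This is part of a larger gap. Limits of Riemannian manifolds with a lower Ricci curvature bound have a rich structure theory, due to Cheeger--Colding \cite{CC} and Colding--Naber \cite{CN}. It has been extended to $\RCD(K,N)$-spaces, that is, to $\CD(K,N)$-spaces whose cotangent norms are Euclidean. These spaces satisfy a splitting theorem (Gigli \cite{Gsplit}), are rectifiable (Mondino--Naber \cite{MN}, see also \cite{DMR,GP,KM}), have constant dimension (Bru\'e--Semola \cite{BS}), and are non-branching (Deng \cite{De}). The proofs rest on the linear heat flow and on the resulting second order calculus. Finsler heat flow is nonlinear and is not contractive in the Wasserstein distance \cite{OS}. Outside the Riemannian class, a splitting theorem is known for smooth Finsler manifolds \cite{Osplit}, and there are rectifiability results which assume the uniqueness of tangent cones \cite{MR}.

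Our purpose is to restore the Lipschitz property of needles and to derive a structure theory from it. Throughout, $(X,\sd)$ is a complete separable metric space with more than one point, $\fm$ is a Borel measure of full support which is finite on bounded sets, and $N \in (1,\infty)$. We write $\lip f(x):=\limsup_{y \to x}|f(y)-f(x)|/\sd(x,y)$.

\begin{definition}[Spaces of Finsler type]
Let $\Lambda \ge 1$. A $\CD(K,N)$-space $(X,\sd,\fm)$ is called a \emph{$\CD_{\Lambda}(K,N)$-space} if, for all Lipschitz functions $f$ and $g$,
\begin{equation}\label{eq:U}
\Lambda^{-1}(\lip g)^2 \le \frac{(\lip(f+g))^2+(\lip(f-g))^2}{2}-(\lip f)^2 \le \Lambda (\lip g)^2 \quad \fm\text{-a.e.}
\end{equation}
\end{definition}

The case $\Lambda=1$ is $\RCD(K,N)$. A complete reversible Finsler manifold $(M,F,\fm)$ with $\Ric_N \ge K$ satisfies $\CD(K,N)$ by \cite{Oint}. It satisfies \eqref{eq:U} if its fundamental tensor obeys
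\begin{equation}\label{eq:UF}
\Lambda^{-1}F^2(w) \le g_v(w,w) \le \Lambda F^2(w) \qquad (v,w \in T_xM,\ v \neq 0).
\end{equation}
This is the usual bound on the uniform convexity and smoothness constants \cite{Ouni}. It places no restriction on the way the norm varies with $x$. The class $\CD_{\Lambda}(K,N)$ is closed under measured Gromov--Hausdorff convergence (Proposition~\ref{pr:closed}).

A \emph{transport ray} of a $1$-Lipschitz function $u$ is a unit speed geodesic $\gamma$, defined on an interval, such that $u(\gamma_t)-u(\gamma_s)=t-s$. We do not require it to be maximal.

\begin{theorem}[Lipschitz continuity of needles]\label{th:needle}
There is $L=L(N,\Lambda)$ with the following property. Let $(X,\sd,\fm)$ be a $\CD_{\Lambda}(K,N)$-space, $u$ a $1$-Lipschitz function, and $\sigma>0$ with $K\sigma^2 \ge -1$. Then any two transport rays $\gamma,\gamma':[-\sigma,\sigma] \to X$ of $u$ satisfy, for $|t| \le \sigma/2$ and $0<r \le \sigma$,
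\begin{gather}
L^{-1}\sd(\gamma_0,\gamma'_0) \le \sd(\gamma_t,\gamma'_t) \le L\,\sd(\gamma_0,\gamma'_0), \label{eq:lip}\\
L^{-1}\fm\big(B(\gamma_0,r)\big) \le \fm\big(B(\gamma_t,r)\big) \le L\,\fm\big(B(\gamma_0,r)\big). \label{eq:vol}
\end{gather}
In particular, $X$ is non-branching.
\end{theorem}

There is no exceptional set of rays, and non-branching is a conclusion rather than a hypothesis. The main application is the following.

\begin{theorem}[Rectifiability and constancy of dimension]\label{th:rect}
For every $\CD_{\Lambda}(K,N)$-space $(X,\sd,\fm)$ there is an integer $n \in [1,N]$ such that the following hold.
\begin{enumerate}[{\rm (i)}]
\item Up to an $\fm$-null set, $X$ is a countable union of Borel sets $E_i$, each of which is bi-Lipschitz to a subset of $\R^n$ and satisfies $\fm|_{E_i} \ll \cH^n$.
\item At $\fm$-almost every point the measured tangent cone is unique. It is an $n$-dimensional normed space with a multiple of the Lebesgue measure.
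\end{enumerate}
\end{theorem}

\begin{theorem}[Splitting]\label{th:split}
Let $(X,\sd,\fm)$ be a $\CD_{\Lambda}(0,N)$-space containing a line. Let $b$ be the Busemann function of the line and $Z:=b^{-1}(0)$. There is a homeomorphism $\R \times Z \to X$, bi-Lipschitz with a constant depending only on $N$ and $\Lambda$, which sends each $\R \times \{z\}$ to a transport ray of $b$. It identifies $\fm$ with the product of the Lebesgue measure and a measure on $Z$.
\end{theorem}

For $\Lambda=1$, Theorem~\ref{th:rect}, the estimate \eqref{eq:vol}, non-branching and an isometric form of Theorem~\ref{th:split} are contained in the works cited above. For $\Lambda>1$ the three theorems are, to our knowledge, new even for limits of smooth Finsler manifolds (Corollary~\ref{cr:Finsler}). An isometric splitting into an $\ell^2$-product fails already for normed spaces. Some assumption like \eqref{eq:U} is needed: the $\ell^{\infty}$-plane is a branching $\CD(0,2)$-space, and there are $\CD$-spaces of non-constant dimension \cite{Ma}. We do not settle rectifiability without \eqref{eq:U}, and we treat only symmetric distances.

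Here is the idea behind Theorem~\ref{th:needle}. We regard $u$ as a solution of the Hamilton--Jacobi equation, and make a dent in it near $\gamma_0$, of width $\delta$ and depth $\delta^2$, keeping its Laplacian bounded above. The curvature-dimension condition preserves this bound as the dent travels along $\gamma$. Two things follow. The integral of the dent is almost conserved, and by the weak Harnack inequality the dent still covers most of a ball of radius comparable to $\delta$ about $\gamma_t$. Conservation prevents two initially disjoint dents from overlapping, so their rays stay apart.

Several ingredients have predecessors. The preservation of Laplacian bounds by the Hopf--Lax semigroup was proved for $\RCD$-spaces by Mondino and Semola \cite{MS}, using heat flow. Our proof differentiates the entropy, as in Gigli's proof of the Laplacian comparison theorem \cite{Gdiff}. Obstacle problems were used to construct functions with Laplacian bounds in \cite{GMo}, and the linearization of a difference of Finsler Laplacians appears in \cite{Osplit}. Deducing the constancy of dimension from the regularity of flows is the strategy of \cite{CN,BS}.

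We collect the known tools in \S\ref{sc:prel} and prove the preservation of Laplacian bounds in \S\ref{sc:HJ}. Theorems~\ref{th:needle}, \ref{th:rect} and \ref{th:split} are proved in \S\ref{sc:needle}, \S\ref{sc:rect} and \S\ref{sc:split}, respectively. Open questions are listed in \S\ref{sc:prob}.

\section{Preliminaries}\label{sc:prel}

Geodesics are minimizing and of constant speed. We denote by $B(x,r)$ the open ball, by $\chi_E$ the characteristic function of $E$, and by $\langle f \rangle_E$ the $\fm$-average of $f$ over $E$.

\subsection{Curvature-dimension condition}

We use $\CD(K,N)$ in the sense of \cite{St}. Apart from the Laplacian comparison \eqref{eq:comp} and stability under convergence, only the following consequences are needed.

\begin{enumerate}[(P1)]
\item $X$ is proper and geodesic, and the Bishop--Gromov inequality holds \cite{St}. In particular $\fm$ is doubling at bounded scales, and $\liminf_{r \to 0}r^{-N}\fm(B(x,r))>0$.

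\item The Poincar\'e inequality $\langle |f-\langle f \rangle_{B(x,r)}| \rangle_{B(x,r)} \le Cr\langle \lip f \rangle_{B(x,2r)}$ holds at bounded scales \cite{Ra}. For $K=-1$ and $r \le 1$, this constant and the doubling constant depend only on $N$.

\item Let $K=-1$ and $\Ent(\rho\fm):=\int \rho\log\rho \,d\fm$. Any two compactly supported probability measures of finite entropy are joined by a $W_2$-geodesic with
\[ \Ent(\mu_s) \le (1-s)\Ent(\mu_0)+s\Ent(\mu_1)+\tfrac12 s(1-s)W_2^2(\mu_0,\mu_1). \]
It is induced by a measure on geodesics of $X$ whose endpoints form an optimal coupling.

\item For each $p \in X$, almost every point is an interior point of a geodesic issuing from $p$. Indeed, by the Brunn--Minkowski inequality \cite{St}, the $\lambda$-intermediate points between $p$ and $B(p,R)$ form a subset of $B(p,R)$ whose measure tends to $\fm(B(p,R))$ as $\lambda \uparrow 1$.
\end{enumerate}

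\subsection{First order calculus}

\subsubsection{Charts and gradients}

By (P1), (P2) and Cheeger's theorem \cite{Ch}, almost all of $X$ is partitioned into countably many \emph{charts} $(U,\phi)$, where $U$ is Borel and $\phi:X \to \R^n$ is Lipschitz. The dimension $n$ may a priori depend on the chart. Every locally Lipschitz function $f$ has, at almost every $x \in U$, a unique differential:
\[ f(y)-f(x)=df(x)\big(\phi(y)-\phi(x)\big)+o\big(\sd(x,y)\big). \]
The formula $|\xi|:=\lip(\xi \circ \phi)(x)$ defines a norm on $T_x^*X:=(\R^n)^*$. We denote the dual norm on $T_xX:=\R^n$ by $\|\cdot\|$.

The function $|df|=\lip f$ is the minimal weak upper gradient \cite{Ch}. Since the descending slope $\limsup_{y \to x}(f(x)-f(y))_+/\sd(x,y)$ is an upper gradient \cite{AGS}, it also equals $|df|$ almost everywhere. The space $W^{1,2}(X)$ is reflexive, compactly supported Lipschitz functions are dense in it, and $d$ extends to it with the chain and Leibniz rules. We have $df=dg$ almost everywhere on $\{f=g\}$. Thus a Lipschitz function on a Borel subset has a well-defined differential almost everywhere on that subset.

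From now on we assume \eqref{eq:U} and put $H(\xi):=|\xi|^2/2$. After removing a null set, we have at every point of every chart
\begin{equation}\label{eq:H}
\Lambda^{-1}|\zeta|^2 \le H(\xi+\zeta)+H(\xi-\zeta)-2H(\xi) \le \Lambda|\zeta|^2 \qquad (\xi,\zeta \in T_x^*X).
\end{equation}
Hence $H$ is $C^1$ and strictly convex, and $DH:T_x^*X \to T_xX$ is a norm-preserving homeomorphism. Define $\nabla f:=DH(df)$.

For $f,g \in W^{1,2}_{\loc}$ there is a measurable field of symmetric linear maps $\bA:T_x^*X \to T_xX$ such that
\begin{equation}\label{eq:A}
\nabla f-\nabla g=\bA\,d(f-g), \qquad \Lambda^{-1}|\zeta|^2 \le \zeta(\bA\zeta) \le \Lambda|\zeta|^2.
\end{equation}
To see this at a point, mollify $H$, average its Hessian along the segment from $dg$ to $df$, and pass to a limit. The maps satisfying \eqref{eq:A} form a compact convex set, and choosing the one of least Hilbert--Schmidt norm gives measurability. In particular,
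\begin{equation}\label{eq:mono}
d(f-g)(\nabla f-\nabla g) \ge \Lambda^{-1}|d(f-g)|^2, \qquad \|\nabla f-\nabla g\| \le \Lambda|d(f-g)|.
\end{equation}

\begin{lemma}[Velocities of geodesics]\label{lm:vel}
\begin{enumerate}[{\rm (i)}]
\item Let $\Phi$ be locally Lipschitz and $t>0$. The following holds for almost every $x$. If $x$ minimizes $\Phi+\sd^2(\cdot,y)/(2t)$ and $\gamma:[0,1] \to X$ is a geodesic from $x$ to $y$, then $(\phi \circ \gamma)'(0)=t\nabla\Phi(x)$.
\item If a $1$-Lipschitz function $u$ is differentiable at $x$, then every non-constant transport ray with $\gamma_0=x$ satisfies $(\phi \circ \gamma)'(0)=\nabla u(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $l:=\sd(x,y)$. Minimality bounds the descending slope of $\Phi$ at $x$ by $l/t$, so $|d\Phi(x)| \le l/t$. It also gives $\Phi(\gamma_s)-\Phi(x) \ge (2s-s^2)l^2/(2t)$. Thus every limit $V$ of the difference quotients of $\phi \circ \gamma$ satisfies $\|V\| \le l$ and $d\Phi(V) \ge l^2/t$. Since $H$ is differentiable, this forces $V=t\nabla\Phi(x)$. In (ii) we similarly have $|du| \le 1$, $\|V\| \le 1$ and $du(V)=1$.
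\end{proof}

\subsubsection{Laplacian and Hopf--Lax semigroup}

For $f \in W^{1,2}_{\loc}$ and $a \in \R$, we write $\Delta f \le a$ if
\[ -\int dh(\nabla f)\,d\fm \le a\int h\,d\fm \]
for all compactly supported Lipschitz functions $h \ge 0$. The inequality then extends to compactly supported $h \ge 0$ in $W^{1,2}$. Lower bounds are defined in the same way, and so are bounds for the linear operator $\cL:=\operatorname{div}(\bA\,d\,\cdot)$. With $\bA$ as in \eqref{eq:A}, the bounds $\Delta f \le a$ and $\Delta g \ge a'$ imply $\cL(f-g) \le a-a'$.

For a lower semicontinuous function $f$ of at most linear growth, put
\[ Q_tf(y):=\min_{x \in X}\Big\{ f(x)+\frac{\sd^2(x,y)}{2t} \Big\}. \]
Then $Q_tf(y)$ is locally Lipschitz on $X \times (0,\infty)$, $Q_tf \uparrow f$ as $t \downarrow 0$, and
\begin{equation}\label{eq:HJ}
\partial_tQ_tf+H(dQ_tf)=0 \quad \text{almost everywhere}
\end{equation}
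(see \cite[\S 3]{AGS}). If $u$ is $1$-Lipschitz, then so is $Q_tu$, and $Q_tu \ge u-t/2$. For $K \le 0$, the Laplacian comparison theorem for $c$-concave functions \cite[Theorem~5.14]{Gdiff}, applied to $tQ_tu$, gives
\begin{equation}\label{eq:comp}
\Delta Q_tu \le \frac{N}{t}+\sqrt{(N-1)|K|}.
\end{equation}
The hypothesis of infinitesimal strict convexity in that theorem is the differentiability of $H$.

\subsection{Elliptic estimates}

We recall the De Giorgi--Moser estimates under the doubling and Poincar\'e inequalities.

\begin{lemma}\label{lm:DGM}
Let $K=-1$ and $\diam X \ge 1$, and let $\bA$ satisfy the bounds in \eqref{eq:A}. There are $C_0 \ge 1$ and $\beta,r_0 \in (0,1)$, depending only on $N$ and $\Lambda$, such that the following hold for $r \le r_0$ and non-negative $w \in W^{1,2}_{\loc}$.
\begin{enumerate}[{\rm (i)}]
\item If $\cL w \ge 0$ in $B(x,r)$, then $\esssup_{B(x,r/2)}w \le C_0\langle w^2 \rangle_{B(x,r)}^{1/2}$.
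\item If $w$ is continuous and $\cL w \le a$ on $X$, where $a \ge 0$, then
\[ \langle w^{\beta} \rangle_{B(x,r)}^{1/\beta} \le C_0\Big( \inf_{B(x,r)}w+ar^2 \Big). \]
\end{enumerate}
\end{lemma}

Part (i) and the case $a=0$ of (ii) are the local boundedness and the weak Harnack inequality for De Giorgi classes \cite[\S\S 4, 7]{KS}, whose proofs involve only balls of radius comparable to $r$. For $a>0$, apply the case $a=0$ to $w+a\omega$. Here $\omega$ solves $\cL\omega=-1$ with zero boundary values on a concentric ball of comparable radius, and $0 \le \omega \le Cr^2$ by the Sobolev inequality and Stampacchia's truncation argument.

\section{Laplacian bounds along the Hopf--Lax semigroup}\label{sc:HJ}

In this section $K=-1$. We first bound the initial slope of the entropy from below.

\begin{lemma}\label{lm:ent}
Let $\mu=q^2\fm$ be a probability measure, with $q \ge 0$ Lipschitz and compactly supported. Let $\mu'$ be a compactly supported probability measure of finite entropy. Suppose that $\Phi$ is locally Lipschitz and $t>0$, and that every optimal coupling of $(\mu,\mu')$ is concentrated on pairs $(x,y)$ such that $x$ minimizes $\Phi+\sd^2(\cdot,y)/(2t)$. Then
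\[ t\int d(q^2)(\nabla\Phi)\,d\fm \le \Ent(\mu')-\Ent(\mu)+\tfrac12 W_2^2(\mu,\mu'). \]
\end{lemma}

\begin{proof}
Take the geodesic $(\mu_s)$ of (P3), induced by a measure $\pi$ on geodesics. These all lie in a bounded set $\Omega$. Put $q_s:=\sqrt{q^2+s^2}$. By Jensen's inequality,
\[ \Ent(\mu_s) \ge 2\int \log q_s \,d\mu_s-\log\int_{\Omega}q_s^2\,d\fm \ge 2\int \log q_s\,d\mu_s-s^2\fm(\Omega). \]
Also $\Ent(\mu) \le 2\int \log q_s\,d\mu$. Hence
\[ \frac{\Ent(\mu_s)-\Ent(\mu)}{s} \ge 2\int \frac1s \log\frac{q_s(\gamma_s)}{q_s(\gamma_0)}\,\pi(d\gamma)-s\,\fm(\Omega). \]
We have $|q_s(\gamma_s)-q_s(\gamma_0)| \le Cs$ and $q_s \ge s$, so $q_s(\gamma_0) \le (1+C)q_s(\gamma_s)$. The integrand is therefore at least $-Cs^{-1}\cdot s/q_s(\gamma_s) \ge -C(1+C)/q(\gamma_0)$, which is $\pi$-integrable. By Lemma~\ref{lm:vel}(i), the integrand converges $\pi$-almost everywhere to $t\,q^{-1}dq(\nabla\Phi)$, evaluated at $\gamma_0$. Fatou's lemma and (P3) give the claim.
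\end{proof}

For a locally bounded measurable function $v$, put $v_*(x):=\lim_{r \downarrow 0}\essinf_{B(x,r)}v$. This function is lower semicontinuous, $v_* \le v$ almost everywhere, and
\begin{equation}\label{eq:ess}
Q_tv_*(y)=\essinf_{x \in X}\Big\{ v(x)+\frac{\sd^2(x,y)}{2t} \Big\}.
\end{equation}

\begin{proposition}\label{pr:HJ}
Let $v=g-k$, where $g$ is $1$-Lipschitz and $k \in W^{1,2}(X)$ has compact support, with $0 \le k \le 1$. If $\Delta v \le A$, then $\Delta Q_tv_* \le A+8$ for all $t \in (0,1]$.
\end{proposition}

\begin{proof}
Call $(x,y)$ a \emph{minimizing pair} if $Q_tv_*(y)=v_*(x)+\sd^2(x,y)/(2t)$. Since $g-1 \le v_* \le g$, such a pair satisfies $\sd^2(x,y)/(2t) \le \sd(x,y)+1$, and therefore
\begin{equation}\label{eq:disp}
\sd^2(x,y) \le 8t.
\end{equation}
Fix a probability measure $\nu=p^2\fm$, with $p \ge 0$ Lipschitz and $Y:=\supp p$ compact. We shall find a measure $\mu$, coupled with $\nu$ by minimizing pairs, whose entropy is not much larger than that of $\nu$.

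\medskip\noindent
\textbf{Step 1} (A penalized problem).
Choose compactly supported Lipschitz functions $k_i \to k$ in $W^{1,2}$ with $0 \le k_i \le 1$, and put $v_i:=g-k_i$. Let $\Omega$ be a large closed ball containing the $4$-neighborhood of $Y$. For $\kappa \in (0,1]$, minimize
\begin{equation}\label{eq:pen}
\int v_i\,d\mu+\frac{W_2^2(\mu,\nu)}{2t}+\frac{2\kappa}{3}\int \rho^{3/2}\,d\fm
\end{equation}
among probability measures $\mu=\rho\fm$ on $\Omega$.

By Kantorovich duality, the middle term is the maximum of $\int \Psi\,d\nu-\int \Phi\,d\mu$ over a compact convex set of pairs $(\Phi,\Psi) \in C(\Omega) \times C(Y)$ satisfying $\Psi(y)-\Phi(x) \le \sd^2(x,y)/(2t)$. The minimax theorem gives a saddle point $(\mu_{i,\kappa};\Phi,\Psi)$. Thus $\mu_{i,\kappa}=q^2\fm$ minimizes \eqref{eq:pen}, and $(\Phi,\Psi)$ is a pair of Kantorovich potentials for $(\mu_{i,\kappa},\nu)$. Moreover $\mu_{i,\kappa}$ minimizes $\int (v_i-\Phi)\,d\mu+\frac{2\kappa}{3}\int \rho^{3/2}\,d\fm$. After adding the same constant to $\Phi$ and $\Psi$, this means that
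\begin{equation}\label{eq:EL}
\kappa q=(\Phi-v_i)_+ \quad \text{on } \Omega.
\end{equation}
We replace $\Phi$ by $\max_{y \in Y}\{\Psi(y)-\sd^2(\cdot,y)/(2t)\}$, which is locally Lipschitz on $X$. This does not increase $\Phi$ and does not change it $\mu_{i,\kappa}$-almost everywhere, so \eqref{eq:EL} is unaffected.

On the unit ball about a maximum point of $\Psi$ we have $\Phi \ge \max\Psi-1/(2t)$. As $\int q^2\,d\fm=1$, it follows that $\max\Psi \le C$, with $C$ independent of $\Omega$, $i$ and $\kappa$. Hence
\[ \Phi-v_i \le C+1-g-\frac{\sd^2(\cdot,Y)}{2t} \quad \text{on } X. \]
The right-hand side is bounded above, and it is negative outside a fixed ball. We take $\Omega$ to contain this ball. Then \eqref{eq:EL} holds on all of $X$, the function $q$ is Lipschitz with compact support, and $q \le C'/\kappa$ with $C'$ independent of $i$ and $\kappa$.

\medskip\noindent
\textbf{Step 2} (Entropy of the minimizer).
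On $\{q>0\}$ we have $d\Phi-dv_i=\kappa\,dq$. Write
\[ \nabla\Phi=\nabla v+(\nabla\Phi-\nabla v_i)+(\nabla v_i-\nabla v). \]
The bound $\Delta v \le A$ and \eqref{eq:mono} give
\begin{align*}
\int d(q^2)(\nabla\Phi)\,d\fm
&\ge -A+\int 2q\Big( \frac{\kappa}{\Lambda}|dq|^2-\Lambda|dq|\,|d(k_i-k)| \Big)\,d\fm \\
&\ge -A-\frac{\Lambda^3}{2\kappa}\int q\,|d(k_i-k)|^2\,d\fm.
\end{align*}
For fixed $\kappa$ the last integral tends to $0$ as $i \to \infty$. By Lemma~\ref{lm:ent},
\begin{equation}\label{eq:entbd}
\Ent(\mu_{i,\kappa}) \le \Ent(\nu)+tA+\tfrac12 W_2^2(\mu_{i,\kappa},\nu)+o(1) \qquad (i \to \infty).
\end{equation}

\medskip\noindent
\textbf{Step 3} (Removing the penalty).
Let $\mu$ be a weak subsequential limit, taken first as $i \to \infty$ and then as $\kappa \to 0$. For fixed $\kappa$ the densities are uniformly bounded, so $\int (v_i-v)\,d\mu_{i,\kappa} \to 0$. Since $v \ge v_*$ almost everywhere and $v_*$ is lower semicontinuous, minimality in \eqref{eq:pen} yields
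\[ \int v_*\,d\mu+\frac{W_2^2(\mu,\nu)}{2t} \le \int v\,d\mu'+\frac{W_2^2(\mu',\nu)}{2t} \]
for every probability measure $\mu'$ on $\Omega$ with bounded density.

The right-hand side can be made arbitrarily close to $\int Q_tv_*\,d\nu$. Indeed, partition $Y$ into finitely many small pieces. Then send each piece onto a set of positive measure on which \eqref{eq:ess} is almost attained for one point of the piece. Consequently every optimal coupling of $(\mu,\nu)$ is concentrated on minimizing pairs. By \eqref{eq:disp}, \eqref{eq:entbd} and the lower semicontinuity of the entropy,
\[ W_2^2(\mu,\nu) \le 8t, \qquad \Ent(\mu) \le \Ent(\nu)+t(A+4). \]

\medskip\noindent
\textbf{Step 4} (Conclusion).
If $(x,y)$ is a minimizing pair, then $y$ minimizes $-Q_tv_*+\sd^2(\cdot,x)/(2t)$. We may therefore apply Lemma~\ref{lm:ent} from $\nu$ to $\mu$, with the potential $-Q_tv_*$. It gives
\[ -\int d(p^2)(\nabla Q_tv_*)\,d\fm \le A+8. \]
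Every compactly supported Lipschitz function $h \ge 0$ is the $W^{1,2}$-limit of $((\sqrt{h}-\ve)_+)^2$ as $\ve \downarrow 0$. These functions are multiples of admissible densities $p^2$, so the proof is complete.
\end{proof}

\section{Lipschitz continuity of needles}\label{sc:needle}

Until the proof of Theorem~\ref{th:needle}, we assume $K=-1$ and $\diam X \ge 1$. Constants depend only on $N$ and $\Lambda$ unless stated otherwise. Fix a $1$-Lipschitz function $u$ and define
\[ u^+:=Q_1u+\tfrac12, \qquad u^-_t:=-Q_{2-t}(-u)-1 \quad (0 \le t \le 1). \]
These functions are $1$-Lipschitz. With $A_0:=N+\sqrt{N-1}$, we obtain from \eqref{eq:HJ} and \eqref{eq:comp} that
\begin{equation}\label{eq:pm}
\begin{gathered}
u^+ \ge u, \qquad u^-_t \le u-\frac{t}{2}, \qquad \partial_tu^-_t+H(du^-_t)=0, \\
\Delta u^+ \le A_0, \qquad \Delta u^-_t \ge -A_0.
\end{gathered}
\end{equation}
If $\gamma$ is a transport ray defined on $[-2,2]$, then using $\gamma_{-1}$ and $\gamma_2$ as competitors shows that
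\begin{equation}\label{eq:touch}
u^+(\gamma_0)=u(\gamma_0), \qquad u^-_t(\gamma_t)=u(\gamma_0)+\frac{t}{2}.
\end{equation}

\subsection{Barriers}

\begin{lemma}\label{lm:bar}
For every $\eta \in (0,1)$ there is $A=A(N,\Lambda,\eta)>A_0$ with the following property. Given $x_0 \in X$ and $\delta \in (0,r_0]$, there is $v \in W^{1,2}_{\loc}$ such that
\[ u^+-\delta^2\chi_{B(x_0,\delta)} \le v \le u^+, \qquad \Delta v \le A, \qquad v_*(x_0) \le u^+(x_0)-(1-\eta)\delta^2. \]
\end{lemma}

\begin{proof}
Put $B:=B(x_0,\delta)$ and let $A>A_0$. By the direct method, the functional $J(f):=\int (H(df)+Af)\,d\fm$ has a minimizer $v$ in the convex set
\[ \cK:=\{ u^+-k \mid k \in W^{1,2}(X),\ 0 \le k \le \delta^2\chi_B \}. \]
The integral is taken over any bounded set containing $B$ and the supports of the variations under consideration.

Let $h \ge 0$ be Lipschitz with compact support. Then $\min\{v+h,u^+\} \in \cK$. The convexity of $H$ and the bound $\Delta u^+ \le A$ give $J(\max\{v+h,u^+\}) \ge J(u^+)$. Therefore
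\[ J(v+h)=J(\min\{v+h,u^+\})+J(\max\{v+h,u^+\})-J(u^+) \ge J(v). \]
Replacing $h$ by $sh$ and differentiating at $s=0$, we obtain $\Delta v \le A$.

Next put $w:=v-u^++\delta^2$, so that $0 \le w \le \delta^2$. Let $\bA$ be associated with the pair $(v,u^+)$ as in \eqref{eq:A}. Suppose that $h \in W^{1,2}$ is compactly supported in $B$ and lies between $0$ and a multiple of $w$. Then $v-sh \in \cK$ for small $s>0$, so $\int (dh(\nabla v)+Ah)\,d\fm \le 0$. Together with $\Delta u^+ \le A_0$, this gives
\begin{equation}\label{eq:var}
\int dh(\bA\,dw)\,d\fm+(A-A_0)\int h\,d\fm \le 0.
\end{equation}

We use \eqref{eq:var} twice. First take $h=\zeta\min\{w/\ve,1\}$, with $\zeta \ge 0$ Lipschitz and compactly supported in $B$, and let $\ve \downarrow 0$. Since $dw=0$ almost everywhere on $\{w=0\}$, we find $\cL w \ge 0$ in $B$. Then take $h=\zeta^2w$, where $\zeta$ is a $(3/\delta)$-Lipschitz cut-off function in $B$ equal to $1$ on $B(x_0,\delta/2)$. This gives
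\[ (A-A_0)\int \zeta^2w\,d\fm \le \Lambda\int w^2|d\zeta|^2\,d\fm \le 9\Lambda\delta^2\fm(B). \]
Hence $\langle w^2 \rangle_{B(x_0,\delta/2)} \le C\delta^4/(A-A_0)$. By Lemma~\ref{lm:DGM}(i), $w \le C\delta^2/\sqrt{A-A_0}$ almost everywhere on $B(x_0,\delta/4)$. It remains to choose $A$ large.
\end{proof}

\subsection{Evolution of barriers}

With $C_0$ and $\beta$ as in Lemma~\ref{lm:DGM}, we fix constants in the following order. Choose $\eta$ so that $(2C_0\eta)^{\beta}=1/4$. Let $A$ be given by Lemma~\ref{lm:bar}, and put $A_1:=A+8$. Finally choose $c \in (0,1)$ with $(A_1+A_0)c^2 \le \eta$.

Let $\gamma$ be a transport ray defined on $[-2,2]$, and let $v$ be the barrier of Lemma~\ref{lm:bar} at $x_0=\gamma_0$. Put $v_0:=v_*$, $v_t:=Q_tv_*$ and
\[ k_t:=(u^-_t-v_t)_+ \qquad (0 \le t \le 1). \]
Let $k'_t$ be obtained in the same way from a second transport ray $\gamma'$ of $u$.

\begin{lemma}\label{lm:evol}
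For $t \in (0,1]$ the following hold.
\begin{enumerate}[{\rm (i)}]
\item $0 \le k_t \le \delta^2$, and $0 \le k_0 \le \delta^2\chi_{\overline{B(\gamma_0,\delta)}}$.
\item $\int k_t\,d\fm \le \e^{A_1t}\int k_0\,d\fm$.
\item $\int \max\{k_t,k'_t\}\,d\fm \ge \e^{-A_0t}\int \max\{k_0,k'_0\}\,d\fm$.
\item If $\gamma_t \in B(y,c\delta)$, then $\langle k_t \rangle_{B(y,c\delta)} \ge 3\delta^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $v_* \ge u-\delta^2$ everywhere, and $v_* \ge u$ outside $\overline{B(\gamma_0,\delta)}$. Since $Q_tu \ge u-t/2 \ge u^-_t$, this proves (i). Combined with \eqref{eq:disp}, it also shows that all the $k_t$ are supported in one compact set. Note that $k_t \to k_0$ pointwise as $t \downarrow 0$.

(ii), (iii) The function $k_t(y)$ is locally Lipschitz on $X \times (0,1]$. Almost everywhere on $\{k_t>0\}$, \eqref{eq:HJ} and \eqref{eq:pm} give
\[ \partial_tk_t=H(dv_t)-H(du^-_t), \qquad dv_t-du^-_t=-dk_t. \]
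Almost everywhere on $\{k_t=0\}$ we have $\partial_tk_t=0$ and $dk_t=0$. By the convexity of $H$,
\[ -dk_t(\nabla u^-_t) \le \partial_tk_t \le -dk_t(\nabla v_t) \quad \text{almost everywhere.} \]
Integrate over $X$, using $\Delta u^-_t \ge -A_0$ on the left and Proposition~\ref{pr:HJ} on the right. For almost every $t$ we get
\[ -A_0\int k_t\,d\fm \le \frac{d}{dt}\int k_t\,d\fm \le A_1\int k_t\,d\fm. \]
The second inequality gives (ii). The first did not use the Laplacian bound of $v_t$. It therefore applies equally to $\max\{k_t,k'_t\}=(u^-_t-Q_t\min\{v_*,v'_*\})_+$, which gives (iii).

(iv) The function $w:=v_t-u^-_t+\delta^2$ is continuous and non-negative. It satisfies $\cL w \le A_1+A_0$ for the operator associated with $(v_t,u^-_t)$. By \eqref{eq:touch} and Lemma~\ref{lm:bar},
\[ w(\gamma_t) \le v_*(\gamma_0)+\frac{t}{2}-u^-_t(\gamma_t)+\delta^2 \le \eta\delta^2. \]
Moreover $1-k_t/\delta^2=\min\{w/\delta^2,1\} \le (w/\delta^2)^{\beta}$. Hence Lemma~\ref{lm:DGM}(ii) yields
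\[ \langle 1-k_t/\delta^2 \rangle_{B(y,c\delta)} \le \big( C_0(\eta+(A_1+A_0)c^2) \big)^{\beta} \le \frac14. \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{th:needle}}

\noindent
\textbf{Step 1} (Volumes).
Let $\gamma,\gamma'$ be transport rays defined on $[-3,3]$, and let $t \in (0,1]$ and $\delta \le r_0$. By Lemma~\ref{lm:evol}(i), (ii) and (iv),
\[ \tfrac34\fm\big(B(\gamma_t,c\delta)\big) \le \e^{A_1}\fm\big(B(\gamma_0,2\delta)\big). \]
The same estimate applies to $s \mapsto \gamma_{t-s}$, which is a transport ray of $-u$ defined on $[-2,2]$. By the doubling property,
\begin{equation}\label{eq:vol1}
C^{-1}\fm\big(B(\gamma_0,\delta)\big) \le \fm\big(B(\gamma_t,\delta)\big) \le C\fm\big(B(\gamma_0,\delta)\big),
\end{equation}
and likewise for $\gamma'$.

\medskip\noindent
\textbf{Step 2} (Distances).
Suppose that $\sd(\gamma_0,\gamma'_0)=3\delta$ with $0<\delta \le r_0$, and that $\sd(\gamma_t,\gamma'_t)<c\delta$. Then $k_0$ and $k'_0$ have disjoint supports. Since $\min\{k_t,k'_t\}=k_t+k'_t-\max\{k_t,k'_t\}$, Lemma~\ref{lm:evol}(i)--(iii) gives
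\[ \int \min\{k_t,k'_t\}\,d\fm \le (\e^{A_1t}-\e^{-A_0t})\,\delta^2\big\{ \fm\big(B(\gamma_0,2\delta)\big)+\fm\big(B(\gamma'_0,2\delta)\big) \big\}. \]
By \eqref{eq:vol1} and doubling, the right-hand side is at most $Ct\,\delta^2\fm(B(\gamma_t,c\delta))$.

On the other hand, $\min\{k_t,k'_t\} \ge k_t+k'_t-\delta^2$, and the ball $B(\gamma_t,c\delta)$ contains both $\gamma_t$ and $\gamma'_t$. By Lemma~\ref{lm:evol}(iv), the left-hand side is at least $\frac12\delta^2\fm(B(\gamma_t,c\delta))$. This is impossible if $t \le t_0:=\min\{r_0,1/(4C)\}$.

If instead $\sd(\gamma_0,\gamma'_0)>3r_0$ and $t \le t_0$, the triangle inequality gives $\sd(\gamma_t,\gamma'_t) \ge \sd(\gamma_0,\gamma'_0)/3$. In all cases, therefore,
\begin{equation}\label{eq:lip1}
\sd(\gamma_0,\gamma'_0) \le \frac{3}{c}\,\sd(\gamma_t,\gamma'_t) \qquad (0 \le t \le t_0).
\end{equation}

\medskip\noindent
\textbf{Step 3} (Iteration).
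In the setting of the theorem, rescale the distance so that $\sigma=6$. The space is then $\CD_{\Lambda}(-1,N)$, and both rays are defined on $[s-3,s+3]$ for every $|s| \le 3$. Apply \eqref{eq:vol1} and \eqref{eq:lip1} to the shifted rays and to their reverses, at most $\lceil 3/t_0 \rceil$ times. This proves \eqref{eq:lip}, and \eqref{eq:vol} for $r \le r_0$. Larger radii follow by doubling.

\medskip\noindent
\textbf{Step 4} (Non-branching).
Let two transport rays of $u$ be defined on the same open interval. The set of times at which they agree is closed, and it is open by \eqref{eq:lip} with small $\sigma$. Thus \emph{two transport rays which agree at an interior time coincide}. Unit speed geodesics issuing from $p$ are transport rays of $\sd(p,\cdot)$, so they cannot branch. \qed

\section{Rectifiability}\label{sc:rect}

We shall prove that Cheeger's charts are bi-Lipschitz on countably many pieces. The point is that Theorem~\ref{th:needle} provides Lipschitz functions which are constant along needles. Their differentials force the flow along needles to act on the chart almost as a translation.

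\subsection{Flows and first integrals}

The next two lemmas are in the spirit of the metric differentiation theory of \cite{CKS}.

\begin{lemma}\label{lm:hull}
Let $S \subset X$ be closed, $\varrho$ a distance on $S$ bi-Lipschitz equivalent to $\sd$, and $\{z_i\}$ a dense sequence in $S$. If $f:S \to \R$ is $1$-Lipschitz for $\varrho$, then, for almost every $x \in S$, $df(x)$ lies in the closed convex hull of the covectors $d[\varrho(z_i,\cdot)](x)$.
\end{lemma}

\begin{proof}
The functions $f_j:=\min_{i \le j}\{f(z_i)+\varrho(z_i,\cdot)\}$ converge to $f$ on $S$. By locality, $df_j(x)$ is one of the listed covectors for almost every $x \in S$. Extend the $f_j$ to $X$ with a common Lipschitz constant. A subsequence converges locally uniformly, and weakly in $W^{1,2}_{\loc}$, to an extension of $f$. The claim follows from Mazur's lemma.
\end{proof}

Fix a dense sequence $\{p_i\}$ in $X$ and put $u_i:=\sd(p_i,\cdot)$.

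\begin{lemma}\label{lm:span}
For almost every $x$, the vectors $\nabla u_i(x)$ span $T_xX$.
\end{lemma}

\begin{proof}
Let $(U,\phi)$ be a chart and $\xi$ a rational covector. The set of $x \in U$ at which $|\xi|<1$ is a countable union of Borel sets on each of which $\xi \circ \phi$ is $1$-Lipschitz. Extend each restriction to a $1$-Lipschitz function on $X$ and apply Lemma~\ref{lm:hull} with $\varrho=\sd$. We find that, almost everywhere, the closed convex hull of $\{du_i(x)\}$ is the unit ball of $T_x^*X$. By strict convexity, $\{du_i(x)\}$ is dense in the unit sphere. Applying $DH$, we see that $\{\nabla u_i(x)\}$ is dense in the unit sphere of $T_xX$.
\end{proof}

Let $u$ be $1$-Lipschitz and $K\sigma^2 \ge -1$. Denote by $S_{\sigma}(u)$ the closed set of points $\gamma_0$, where $\gamma:[-\sigma,\sigma] \to X$ runs over the transport rays of $u$. By Theorem~\ref{th:needle}, the \emph{flow} $T_t\gamma_0:=\gamma_t$ is well defined on $S_{\sigma}(u)$ for $|t| \le \sigma/2$. Each $T_t$ is $L$-bi-Lipschitz, and
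\[ \sd(T_tx,T_{t'}x') \le L\,\sd(x,x')+|t-t'|. \]
Moreover, for Borel sets $E \subset X$,
\begin{equation}\label{eq:compr}
\fm(T_t^{-1}E) \le C\fm(E).
\end{equation}
Indeed, take a compact set $D \subset T_t^{-1}E$ and a maximal $r$-separated subset $\{x_i\}$ of $D$. By \eqref{eq:vol} and doubling,
\[ \fm(D) \le \sum_i \fm\big(B(x_i,r)\big) \le C\sum_i \fm\big(B(T_tx_i,r/2L)\big). \]
The last balls are disjoint and lie in the $r$-neighborhood of $T_tD$. Letting $r \downarrow 0$ proves \eqref{eq:compr}.

\begin{lemma}[First integrals]\label{lm:first}
For $a \in \R$, let $S':=\{x \in S_{\sigma}(u) \mid |u(x)-a| \le \sigma/8\}$. There are Lipschitz functions $\theta_1,\theta_2,\ldots$ on $X$ such that $\theta_i(T_tx)=\theta_i(x)$ whenever $x,T_tx \in S'$, and $du,d\theta_1,d\theta_2,\ldots$ span $T_x^*X$ at almost every $x \in S'$.
\end{lemma}

\begin{proof}
Put $Px:=T_{a-u(x)}x$ for $x \in S'$. By the uniqueness of rays, $P(T_tx)=Px$ whenever $x,T_tx \in S'$. By \eqref{eq:lip},
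\[ \varrho(x,x'):=|u(x)-u(x')|+\sd(Px,Px') \]
is a distance on $S'$ bi-Lipschitz equivalent to $\sd$. Choose $\{z_i\}$ dense in $S'$, and let $\theta_i$ be a Lipschitz extension of $\sd(Pz_i,P\,\cdot)$. The differential of $\varrho(z_i,\cdot)$ lies almost everywhere in the span of $du$ and $d\theta_i$. Now apply Lemma~\ref{lm:hull} to small multiples of the coordinates of the charts.
\end{proof}

\subsection{Injectivity of charts}

\begin{proposition}\label{pr:inj}
Let $(U,\phi)$ be a chart. For almost every $x_0 \in U$,
\[ \liminf_{y \to x_0}\frac{|\phi(y)-\phi(x_0)|}{\sd(x_0,y)}>0. \]
\end{proposition}

\begin{proof}
Let $n$ be the dimension of the chart. In this proof, $|\cdot|$ applied to vectors is the Euclidean norm.

\medskip\noindent
\textbf{Step 1} (Good sets).
By (P4), the union of the sets $S_{\sigma}(u_i)$ over $\sigma>0$ has full measure for each $i$. We use Lemmas~\ref{lm:span} and \ref{lm:first}, with rational $\sigma$ and $a$, together with Lusin's theorem. They allow us to cover almost all of $U$ by countably many compact sets $S \subset U$, each with the following data.

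There is $\sigma>0$, and for each $j=1,\ldots,n$ there are a function $f_j \in \{u_i\}$ with flow $T^j$, a number $a_j$, and a Lipschitz map $\Theta_j=(f_j,\theta_1,\ldots,\theta_l)$ formed from the corresponding first integrals. They satisfy:
\begin{enumerate}[(a)]
\item $S \subset S_{2\sigma}(f_j) \cap \{|f_j-a_j|<\sigma/8\}$;
\item all the $u_i$ and $\Theta_j$ are differentiable at every point of $S$, and both $d\Theta_j$ and the norm of $T_xX$ are continuous on $S$;
\item at every point of $S$, each $d\Theta_j$ is injective and $\nabla f_1,\ldots,\nabla f_n$ form a basis.
\end{enumerate}
Put $e_0:=(1,0,\ldots,0)$. Then
\begin{equation}\label{eq:equiv}
\Theta_j(T^j_ty)=\Theta_j(y)+te_0 \qquad \text{whenever } y,T^j_ty \in S.
\end{equation}
By (a), this identity also holds for every $y \in S$ and all sufficiently small $t$. Hence $d\Theta_j(\nabla f_j)=e_0$ on $S$ by Lemma~\ref{lm:vel}(ii).

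Fix a density point $x_0$ of $S$. After an affine change of $\phi$, we may assume that $\phi(x_0)=0$ and that $\nabla f_j(x_0)=e_j$ is the standard basis of $\R^n$. Below, $C$ may depend on $x_0$ and on the data, but not on the small radius $r$. We write $\omega(r)$ for quantities which tend to $0$ with $r$, and $B_r:=B(x_0,r)$.

\medskip\noindent
\textbf{Step 2} (The flows are almost translations).
Let $y$ and $z=T^j_ty$ lie in $S \cap B_{Cr}$. Let $(y',t')$ tend to $(y,t)$, with $y'$ and $z'=T^j_{t'}y'$ in $S$. By \eqref{eq:equiv},
\[ \Theta_j(z')-\Theta_j(z)=\Theta_j(y')-\Theta_j(y)+(t'-t)\,d\Theta_j(x_0)e_j. \]
Expand $\Theta_j$ at $z$ and at $y$. Both differentials are within $\omega(r)$ of the injective map $d\Theta_j(x_0)$, and $\sd(z,z') \le L\,\sd(y,y')+|t-t'|$. We obtain
\begin{equation}\label{eq:trans}
\limsup \frac{|\phi(z')-\phi(z)-(\phi(y')-\phi(y))-(t'-t)e_j|}{\sd(y,y')+|t-t'|} \le \omega(r).
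\end{equation}

\medskip\noindent
\textbf{Step 3} (A map with small derivative).
For $y \in X$ and small $s \in \R^n$, define successively $y_0:=y$ and $y_j:=T^j_{s_j}y_{j-1}$. Let $G$ be the set of pairs $(y,s)$ for which $y_0,\ldots,y_n$ all lie in $S$. The map $T(y,s):=y_n$ is Lipschitz on $G$. For $|\tau| \le r$, put
\[ G_{\tau}:=\{ y \in B_{2r} \mid (y,\tau-\phi(y)) \in G \}, \qquad R_{\tau}(y):=T\big(y,\tau-\phi(y)\big). \]
Then $R_{\tau}$ is $C$-Lipschitz on $G_{\tau}$, and
\begin{equation}\label{eq:move}
\sd\big(y,R_{\tau}(y)\big) \le \sqrt{n}\,|\tau-\phi(y)|.
\end{equation}

Add up \eqref{eq:trans} over $j=1,\ldots,n$. The change $-(\phi(y')-\phi(y))$ in the time parameters cancels the change $\phi(y')-\phi(y)$ in the initial point. Thus the pointwise Lipschitz constant of $\phi \circ R_{\tau}$, relative to $G_{\tau}$, is at most $\omega(r)$. Each $u_i$ is differentiable at $R_{\tau}(y) \in S$, and the differentials are uniformly bounded by (b). Hence, uniformly in $i$, $\tau$ and $y \in G_{\tau}$,
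\begin{equation}\label{eq:small}
\limsup_{G_{\tau} \ni y' \to y}\frac{|u_i(R_{\tau}(y'))-u_i(R_{\tau}(y))|}{\sd(y,y')} \le \omega(r).
\end{equation}

\medskip\noindent
\textbf{Step 4} (The domain is large).
By \eqref{eq:compr}, for every $|s| \le Cr$,
\[ \fm\big(\{ y \in B_{2r} \mid (y,s) \notin G \}\big) \le C\fm(B_{Cr} \setminus S) \le \omega(r)\fm(B_r). \]
Integrate over $s$ and substitute $s=\tau-\phi(y)$. By Fubini's theorem,
\[ \int_{|\tau| \le r}\fm(B_{2r} \setminus G_{\tau})\,d\tau \le \omega(r)\,r^n\fm(B_r). \]
We can therefore choose $\tau=\tau(r)$ such that $|\tau| \le \omega(r)r$ and $\fm(B_{2r} \setminus G_{\tau}) \le \omega(r)\fm(B_r)$. By doubling, every point of $B_r$ is then within $\omega(r)r$ of $G_{\tau}$.

\medskip\noindent
\textbf{Step 5} (Conclusion).
Let $g_i$ be a $C$-Lipschitz extension of $u_i \circ R_{\tau}$ to $X$. At density points of $G_{\tau}$, the upper limit in \eqref{eq:small} equals $\lip g_i$. Together with Step 4, this gives $\langle \lip g_i \rangle_{B_{2r}} \le \omega(r)$. By (P2), the mean oscillation of $g_i$ on $B_r$ is at most $\omega(r)r$. As $g_i$ is $C$-Lipschitz and $\fm$ is doubling, its oscillation on $B_{r/2}$ is also at most $\omega(r)r$, uniformly in $i$. Since $\sd(z,z')=\sup_i|u_i(z)-u_i(z')|$, we conclude that
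\[ \diam R_{\tau}(G_{\tau} \cap B_{r/2}) \le \omega(r)r. \]

Given $y$ close to $x_0$, put $r:=4\,\sd(x_0,y)$. Choose $x',y' \in G_{\tau} \cap B_{r/2}$ within $\omega(r)r$ of $x_0$ and $y$, respectively. By \eqref{eq:move},
\begin{align*}
\sd(x_0,y) &\le \sd\big(x',R_{\tau}(x')\big)+\sd\big(y',R_{\tau}(y')\big)+\omega(r)r \\
&\le \sqrt{n}\,|\phi(y)|+\omega(r)r.
\end{align*}
The last term can be absorbed into the left-hand side when $r$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rect}}

Let $(U,\phi)$ be a chart of dimension $n$. By Proposition~\ref{pr:inj}, almost every $x \in U$ satisfies, for some integer $j$,
\[ \sd(x,y) \le j\,|\phi(x)-\phi(y)| \qquad \text{for all } y \in B(x,1/j). \]
Dividing the set of such $x$ into pieces of diameter less than $1/j$, we cover almost all of $U$ by countably many Borel sets $E$ on which $\phi$ is bi-Lipschitz. By De Philippis--Marchese--Rindler \cite{DMR}, the push-forward of $\fm|_U$ by $\phi$ is absolutely continuous with respect to the Lebesgue measure. Hence $\fm|_E=\vartheta\,\cH^n|_E$ for some density $\vartheta$.

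Kirchheim's theorem \cite{Ki} states that, at $\cH^n$-almost every $x \in E$, the spaces $(E,r^{-1}\sd,r^{-n}\cH^n,x)$ converge as $r \downarrow 0$ to an $n$-dimensional normed space with its Hausdorff measure. Almost every point of $E$, with respect to $\fm$, is in addition an $\fm$-density point of $E$ and a Lebesgue point of $\vartheta$ with $0<\vartheta<\infty$. At such a point, doubling shows that $E$ is $o(r)$-dense in $B(x,r)$. Thus $X$ has the same unique tangent cone as $E$, and
\begin{equation}\label{eq:dens}
0<\lim_{r \downarrow 0}r^{-n}\fm\big(B(x,r)\big)<\infty.
\end{equation}
In particular $n \le N$ by (P1).

It remains to show that all charts of positive measure have the same dimension. Take two such charts. By (P4) and Fubini's theorem, we can choose distinct points $x$ and $y$, one in each chart and both satisfying \eqref{eq:dens}, such that some geodesic from $x$ extends beyond $y$ and some geodesic from $y$ extends beyond $x$. Then any geodesic between $x$ and $y$ can be prolonged by either one of these extensions. Let $z$ be its midpoint.

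The points $y$ and $z$ are interior points of a transport ray of $\sd(x,\cdot)$. The points $x$ and $z$ are interior points of a transport ray of $\sd(y,\cdot)$. Finitely many applications of \eqref{eq:vol} show that $\fm(B(x,r))/\fm(B(y,r))$ stays bounded away from $0$ and $\infty$ as $r \downarrow 0$. By \eqref{eq:dens}, the two dimensions are equal. \qed

\section{Splitting theorem}\label{sc:split}

\subsection{Proof of Theorem~\ref{th:split}}

Let $\ell:\R \to X$ be a line, and put
\[ b(x):=\lim_{t \to \infty}\{t-\sd(x,\ell_t)\}, \qquad \bar{b}(x):=\lim_{t \to \infty}\{\sd(x,\ell_{-t})-t\}. \]
These functions are $1$-Lipschitz and $b \le \bar{b}$, with equality on $\ell$. Taking limits of geodesics, we see that every point is the initial point of a transport ray of $b$ defined on $[0,\infty)$. Likewise it is the terminal point of a transport ray of $\bar{b}$ defined on $(-\infty,0]$. Hence, for all $\sigma>0$,
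\[ -Q_{\sigma}(-b)=b+\frac{\sigma}{2}, \qquad Q_{\sigma}\bar{b}=\bar{b}-\frac{\sigma}{2}. \]
Letting $\sigma \to \infty$ in \eqref{eq:comp}, we get $\Delta b \ge 0$ and $\Delta\bar{b} \le 0$. By Lemma~\ref{lm:DGM}(ii) with $a=0$, the zero set of $\bar{b}-b$ is open. Therefore $\bar{b}=b$ and $\Delta b=0$, and through every point there passes a transport ray of $b$ defined on $\R$.

Since $K=0$, Theorem~\ref{th:needle} applies with every $\sigma$. These rays are thus unique, and their flow $(T_t)_{t \in \R}$ is a group of $L$-Lipschitz maps. The map $(t,z) \mapsto T_tz$ is a bijection from $\R \times Z$ to $X$. Writing $D:=\sd(T_tz,T_{t'}z')$, we have
\[ D \le |t-t'|+L\,\sd(z,z'), \qquad |t-t'| \le D, \qquad \sd(z,z') \le 2LD. \]
So this bijection is bi-Lipschitz.

Finally, if $h$ is Lipschitz with compact support, then so is $h \circ T_t$. By Lemma~\ref{lm:vel}(ii) and $\Delta b=0$,
\[ \frac{d}{dt}\int h \circ T_t\,d\fm=\int d(h \circ T_t)(\nabla b)\,d\fm=0. \]
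Thus $\fm$ corresponds to a Radon measure on $\R \times Z$ which is invariant under translations of the first factor. Such a measure is a product with the Lebesgue measure. \qed

\subsection{Limits of Finsler manifolds}

The following is proved in the same way as the stability of the $\RCD$ condition in \cite{GMS}.

\begin{proposition}\label{pr:closed}
A pointed measured Gromov--Hausdorff limit of $\CD_{\Lambda}(K,N)$-spaces is a $\CD_{\Lambda}(K,N)$-space, unless it is a point.
\end{proposition}

\begin{proof}
The limit satisfies $\CD(K,N)$ by \cite{St,LV}, see also \cite{GMS}. The energies $\Ch(f):=\int H(df)\,d\fm$ converge in the sense of Mosco \cite[Theorem~6.8]{GMS}. This means that they are lower semicontinuous along weakly $L^2$-convergent sequences, and that every function is the strong $L^2$-limit of a recovery sequence along which they converge. Each space of the sequence satisfies
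\[ 2\Lambda^{-1}\Ch(g) \le \Ch(f+g)+\Ch(f-g)-2\Ch(f) \le 2\Lambda\Ch(g). \]
The upper bound passes to the limit by taking recovery sequences for $f$ and $g$. The lower bound does so by taking them for $f+g$ and $f-g$.

To localize these inequalities, let $f$, $g$ and $\zeta$ be compactly supported Lipschitz functions. Replace $g$ by $\zeta\cdot\operatorname{dist}(g,\ve\mathbb{Z})$, whose differential is $\pm\zeta\,dg+O(\ve)$. The integrands are even in this differential. Letting $\ve \downarrow 0$, we obtain the same inequalities with $\zeta\,dg$ in place of $dg$. Approximating characteristic functions by $\zeta$ gives \eqref{eq:U}.
\end{proof}

\begin{corollary}[Structure of limits]\label{cr:Finsler}
Let $(M_i,F_i,\fm_i,x_i)$ be pointed, connected, complete, reversible Finsler manifolds satisfying \eqref{eq:UF} and $\Ric_N \ge K_i$, where $K_i \to K$. Normalize $\fm_i(B(x_i,1))=1$. Then a subsequence converges in the pointed measured Gromov--Hausdorff sense, and every limit other than a point satisfies the conclusions of Theorems~\ref{th:needle} and \ref{th:rect}.

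If moreover $K=0$ and $x_i$ is the midpoint of a minimizing geodesic whose length tends to infinity, then every limit splits as in Theorem~\ref{th:split}.
\end{corollary}

\begin{proof}
The Hessian of $(F_i^*)^2/2$ is dual to $g_v$, so \eqref{eq:UF} implies \eqref{eq:H}. Precompactness follows from (P1). By Proposition~\ref{pr:closed}, a limit satisfies \eqref{eq:U}, and it satisfies $\CD(K,N)$ by the stability of that condition. In the last case the geodesics subconverge to a line.
\end{proof}

No lower volume bound is assumed here, and no bound on the flag or tangent curvature. Since the limits are non-branching, the needle decomposition and the sharp isoperimetric inequalities of \cite{CM} apply to them.

\section{Further problems}\label{sc:prob}

\begin{enumerate}[(A)]
\item \emph{Degenerate norms.}
Is every $\CD(K,N)$-space with $N<\infty$ rectifiable? Theorem~\ref{th:needle} is false in this generality. However, the proof of Proposition~\ref{pr:inj} needs only sufficiently many Lipschitz flows of bounded compression, defined on sets of positive measure. One may hope to select such flows even when geodesics branch.

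\item \emph{Asymmetric distances.}
Condition \eqref{eq:UF} bounds the reversibility constant, and the evolution of barriers runs in one time direction. We therefore expect the results to extend to limits of non-reversible Finsler manifolds, and to the asymmetric spaces proposed in \cite[\S 8(C)]{Oneedle}. This requires asymmetric versions of the tools in \S\ref{sc:prel} and of Proposition~\ref{pr:closed}.

\item \emph{The cross-section.}
For $\Lambda=1$ the factor $Z$ in Theorem~\ref{th:split} is again a curvature-dimension space \cite{Gsplit}. For $\Lambda>1$, does it carry a bi-Lipschitz equivalent distance with a lower curvature bound?

\item \emph{Tangent cones along geodesics.}
For $\Lambda=1$ they vary H\"older continuously \cite{CN,De}. Is there an analogue for $\Lambda>1$, after each cone is given a suitable distance depending on the direction of the geodesic?
\end{enumerate}

\end{document}
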